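\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\large\bfseries}{\thesubsection}{0.5em}{}
\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Fu}{\mathsf F}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\fl}{\overline{\mathbb F}_\ell}
\newcommand{\Ho}{\mathrm{Hom}}
\newcommand{\En}{\mathrm{End}}
\newcommand{\Irr}{\mathrm{Irr}}
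\newcommand{\gl}{\mathrm{GL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\hs}{\hat\sigma}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\tp}{\tilde\pi}
\title{Modular standard modules of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $\ell$-modular standard modules for every connected reductive group over a non-archimedean local field and every prime $\ell$ different from the residue characteristic, and we prove a Langlands classification in terms of them. If $\ell$ does not divide the order of the Weyl group, we show that the tempered data of the classification can be taken to come from characteristic zero. Suppose that the cuspidal support also has an invariant lift, as it does in the principal series of a quasi-split group. Then each irreducible modular representation is the cosocle of the reduction of a lattice in a canonical tempered representation, and the resulting decomposition matrix is unitriangular.
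\end{abstract}

\section{Introduction}
Let $F$ be a non-archimedean local field whose residue field has $q$ elements and characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group with absolute Weyl group $W$. We fix a prime $\ell\neq p$ and put $k=\fl$. Over $\CC$, the Langlands classification presents each irreducible representation of $G$ as the unique irreducible quotient of a standard module built from tempered data, and the multiplicity matrix of the standard modules is unitriangular. Both the statement and the proof rest on the absolute values of the exponents of a representation. Over $k$ all exponents are roots of unity, so even the formulation of such a result is a problem.

For $\gl_n$ and its inner forms, the irreducible $k$-representations were classified in terms of multisegments by Vignéras \cite{Vig98} and Mínguez--Sécherre \cite{MS}. Droschl \cite{Dro25} took up the problem of constructing modular standard modules and gave two constructions for $\gl_n$. One reduces Whittaker lattices modulo $\ell$, and the other uses generic extensions for the cyclic quiver. For the second he proved the unique quotient property, provided no cuspidal factor is fixed by the twist by $|\det|$. Both constructions depend on Whittaker models and multisegments. For other groups there are lifting results at banal primes \cite{DHKM2,Dro26}. Dat \cite{Dat05} proved a Langlands classification over valued fields, but $k$ carries only the trivial valuation.

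In this paper we treat arbitrary $G$ and $\ell$. Although the exponents lose their real parts modulo $\ell$, the zeros of Harish-Chandra's $j$-functions survive, and for each zero we can draw a real affine hyperplane. The parabolic subgroups correspond to the chambers at infinity of this arrangement. We extend the algebra of intertwining operators to all chambers. An irreducible representation then has a support in a real vector space, and the point of the support nearest to the origin leads to its Langlands datum.

We need some notation to state the results. Let $\sigma$ be an irreducible cuspidal $k$-representation of a Levi subgroup $M$, and let $\Irr_\sigma$ be the set of irreducible representations of $G$ with cuspidal support $(M,\sigma)$. Let $\Gamma$ be the stabilizer of $\sigma$ in $N_G(M)/M$. Let $V$ be the Euclidean space of positive unramified characters $\nu^x$ of $M$. Each root hyperplane $\{\alpha=0\}$ in $V$ has a rank one $j$-function, and we denote its order of vanishing at $\sigma$ by $m_\alpha$. If $m_\alpha<0$, we call the hyperplane a \emph{mirror}. If $m_\alpha>0$, we choose $m_\alpha$ affine hyperplanes parallel to it, counted with multiplicity. We call them \emph{walls} and require the choice to be $\Gamma$-stable. The walls play the role of real logarithms of the reducibility points.

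We construct a linear category $A$ whose objects are the chambers cut out by the walls and mirrors. For $x\in V$, the chambers whose closure contains $x$ form a subcategory $A^x$, which involves only the stabilizer $\Gamma_x$ and the hyperplanes through $x$. An $A^x$-module $\tau$ is \emph{tempered} if $\tau(C)\neq0$ only when $x$ is the point of $\overline C$ nearest to $0$. This is a form of Casselman's criterion. A \emph{datum} $(x,\tau)$ consists of a point $x$, taken from a fixed set of representatives of $V/\Gamma$, and a simple tempered $A^x$-module $\tau$. Each parabolic subgroup $P$ with Levi factor $M$ determines a chamber $C_P$ at infinity and a chamber $C_P^x$ at $x$. We call the datum \emph{aperiodic} if the induced module $\tau\otimes_{A^x}A$ is generated by its values on the $C_P$.

\begin{thmintro}\label{T1}
Let $G$, $\ell\ne p$, $\sigma$ and the walls be arbitrary. To each datum $(x,\tau)$ is attached a representation $\Sc(x,\tau)$ of $G$ of finite length with the following properties.
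\begin{enumerate}
\item The multiplicity of $\sigma$ in the Jacquet module $r_{\overline P}\,\Sc(x,\tau)$ is $\sum_{w\in\Gamma_x\backslash\Gamma}\dim\tau(C^x_{wP})$.
\item If $(x,\tau)$ is aperiodic, then $\Sc(x,\tau)$ has an irreducible cosocle $\langle x,\tau\rangle$, which occurs in it with multiplicity one.
\item The map $(x,\tau)\mapsto\langle x,\tau\rangle$ is a bijection from the aperiodic data to $\Irr_\sigma$.
\item If $\langle x',\tau'\rangle$ occurs in $\Sc(x,\tau)$ and $(x',\tau')\neq(x,\tau)$, then $\|x'\|>\|x\|$.
\end{enumerate}
\end{thmintro}

The classification depends on the walls, and it says nothing if they all pass through the origin. The next theorem provides a choice for which no new tempered objects appear modulo $\ell$.

\begin{thmintro}\label{T2}
Assume $\ell\nmid|W|$ and let $\sigma$ be arbitrary. The walls can be chosen, away from the origin, so that every $A^x$ has a lift to characteristic zero with the following property. Reduction modulo $\ell$ is a bijection from the simple tempered modules of the lift with trivial central character to the simple tempered $A^x$-modules.
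\end{thmintro}

When $\sigma$ itself lifts there is a canonical choice of walls, and the result can be stated without the category $A$. We identify $\CC$ with an algebraically closed $\ell$-adic field. An \emph{invariant lift} of $\sigma$ is an integral cuspidal representation $\ts$ which reduces to $\sigma$, is fixed by $\Gamma$, and has a central character of finite order prime to $\ell$. If $M$ is a torus, the Teichmüller lift is invariant. If $G=\gl_n(F)$ and $\ell>n$, every $\sigma$ has an invariant lift: lift the factors by \cite[III.5]{Vig96}, twist them, and use equal lifts for equal factors.

Call an unramified character $\chi$ of $M$ \emph{$\ell$-regular} if it reduces to the trivial character and $\chi/|\chi|$ has finite order prime to $\ell$. Let $\mathcal T$ be the set of irreducible tempered representations of $G$ with cuspidal support $(M,\ts\chi)$ for some $\ell$-regular $\chi$. The \emph{height} of such a representation is $\|x\|$, where $|\chi|=\nu^x$.

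\begin{thmintro}\label{T3}
Assume that $\ell\nmid|W|$ and that $\ts$ is an invariant lift of $\sigma$. Then $\mathcal T$ is a finite set of integral representations, and the following holds for $\pi\in\Irr_\sigma$.
\begin{enumerate}
\item Among the members of $\mathcal T$ whose reduction contains $\pi$, there is exactly one of maximal height. We denote it by $\tp$.
\item There is a lattice in $\tp$ whose reduction has cosocle $\pi$ and contains $\pi$ only once.
\item The map $\pi\mapsto\tp$ is injective. The matrix of multiplicities of the $\pi'\in\Irr_\sigma$ in the reductions of the $\tp$ is unitriangular when ordered by height.
\end{enumerate}
\end{thmintro}

None of the theorems assumes that $\ell$ is banal, that $G$ is tame or that types exist. They do not classify the cuspidal representations themselves. Aperiodicity is a finite condition of linear algebra, and we do not give a combinatorial description of it for general $G$.

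Several ideas are borrowed from neighbouring theories. Section \ref{S:int} is a local, modular variant of the work of Heiermann \cite{Hei} and Solleveld \cite{Sol}, combined with quasi-projectivity as used in \cite{Vig98}. The category $A$ is modelled on Webster's weighted KLR algebras \cite{Web} and on Liu's algebraic KZ functor \cite{Liu}. We define it by conditions in codimension one, in the spirit of \cite{GKV}. Standard modules for double affine Hecke algebras appear in \cite{Suz,Vas}. Theorem \ref{T3} is a $p$-adic analogue of the canonical basic sets of Geck--Rouquier and Geck \cite{GR,Geck}, which were related to Cherednik algebras in \cite{CGG}. For affine Hecke algebras with equal parameters, a similar triangularity comes from Lusztig's asymptotic ring \cite{Lus}.

\section{Notations}

\subsection{Representations}
All representations are smooth, and $i_P$, $r_P$ denote normalized parabolic induction and restriction. We use \cite{Vig96} for the basic theory. Let $K$ be a finite extension of the completed maximal unramified extension of $\mathbb Q_\ell$, with ring of integers $\OO$ and uniformizer $\varpi$. We fix an isomorphism $\overline K\cong\CC$ and use the positive square root of $q$. We enlarge $K$ whenever necessary.

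Let $\PP(M)$ be the set of parabolic subgroups with Levi factor $M$. Write $W(M)=N_G(M)/M$, which is a subquotient of $W$. We define $\Irr_\sigma$ as the set of irreducible quotients of the $i_P\sigma$ with $P\in\PP(M)$. Every irreducible representation lies in $\Irr_\sigma$ for a pair $(M,\sigma)$ which is unique up to conjugacy; apply \cite[II.2]{Vig96} to the contragredient.

Let $Z_M$ be the centre of $M$ and $M^1$ the subgroup generated by the compact subgroups. Put $\Lambda=M/M^1$ and $V=\Ho(\Lambda,\RR)$. We regard $m\in\Lambda$ as a linear form on $V$ and set $\nu^x(m)=q^{m(x)}$. The group $W(M)$ acts faithfully on $V$, and we fix an invariant scalar product defined over $\mathbb Q$. The coroots cut $V$ into cones indexed by $\PP(M)$. We let $V_P$ be the cone which is positive for the \emph{opposite} subgroup $\overline P$.

The finite group $M/M^1Z_M$ is killed by the order of the centre of the derived group of $M$, and this order divides $|W|$. Hence
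\begin{equation}\label{E:index}
\ell\nmid|W|\quad\Longrightarrow\quad\ell\nmid[M:M^1Z_M].
\end{equation}

\subsection{Deformations of cuspidal representations}
We treat two cases simultaneously. In each we define a lattice $X\subseteq\Lambda$ of finite index, a power series ring $S$ and an $S[M]$-module $\hs$. We write $e^m$ for the image of $m\in X$ in $S$.
\begin{itemize}
\item[(a)] Here $\ell$ and $\sigma$ are arbitrary. The restriction of $\sigma$ to $M^1$ is semisimple of finite length. Let $\sigma'$ be an isotypic component and $M'$ its stabilizer, so that $\sigma=\mathrm{Ind}_{M'}^M\sigma'$. Put $X=M'/M^1$, let $S$ be the completion of $k[X]$ at the trivial character, and put $\hs=\mathrm{Ind}_{M'}^M(\sigma'\otimes S)$.
\item[(b)] Here $\ell\nmid|W|$ and $\ts$ is an invariant lift. Put $X=\Lambda$ and let $S$ be the completion of $\OO[\Lambda]$ at the trivial character. Let $\hs$ be the tensor product of a lattice in $\ts$ with $S$.
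\end{itemize}
In case (a), the completion $S'$ of $k[\Lambda]$ is finite and free over $S$, and $\hs\otimes_SS'=\sigma\otimes S'$. If $\ell\nmid|W|$, then $S'=S$ by \eqref{E:index}. In particular, case (b) reduces to case (a) modulo $\varpi$.

The group $\Gamma$ acts faithfully on $S$, and $S$ is finite over the complete noetherian local ring $Z=S^\Gamma$. For $w\in\Gamma$ there is a $w$-semilinear isomorphism ${}^w\hs\to\hs$. Let $\KK$ be the fraction field of $S$, and write $\sim$ for equality up to $S^\times$. Let $\Sigma$ be the set of primitive elements of $X$ which are proportional to coroots. For $\alpha\in\Sigma$, the element $z_\alpha=e^\alpha-1$ is a prime of $S$.

\begin{lemma}\label{L:cusp}
Let $\mathcal M$ be the category of $Z[M]$-subquotients of finite sums of the ${}^w\hs$, $w\in W(M)$. Every $U\in\mathcal M$ decomposes functorially as
\[U=(\hs\otimes_SE(U))\oplus U'',\qquad E(U)=\Ho_{Z[M]}(\hs,U),\]
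where $\sigma$ is not a subquotient of $U''$. The functor $E$ is exact.
\end{lemma}
\begin{proof}
Let $K_0$ be an open pro-$p$ subgroup with $n=\dim\sigma^{K_0}>0$. We claim that the Hecke algebra of $(M,K_0)$ over $Z$ maps onto $\En_S(\hs^{K_0})$. Its image is finite over $Z$ and maps onto $\En_k(\sigma^{K_0})$. By lifting matrix units we can write it as $M_n(S_0)$ for a local $Z$-subalgebra $S_0\subseteq S$.

Suppose $S_0\neq S$. Then some surjection $S\to k[\epsilon]/(\epsilon^2)$ sends $S_0$ to $k$. It has the form $e^m\mapsto1+\epsilon\phi(m)$ with $\phi\colon X\to k$ additive and non-zero. The corresponding self-extension of $\sigma$ splits on $K_0$-invariants, and hence splits. Passing to $\sigma'$, we obtain $a\in\En_{M^1}(\sigma')$ with
\[\sigma'(m)a\sigma'(m)^{-1}-a=\phi(m)\qquad(m\in M').\]
The lattice $M'/M^1$ acts on this matrix algebra through an irreducible projective representation. Its commutators are roots of unity in $k$, so they have order prime to $\ell$. The conjugation action therefore factors through a finite group of order prime to $\ell$. This forces $\phi=0$, and the claim follows.

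By Morita theory, the smooth $Z[M]$-modules killed by the annihilator of $\hs$ are exactly the $\hs\otimes_SE$. They include the ${}^w\hs$ with $w\in\Gamma$. For $w\notin\Gamma$, the only simple subquotient of ${}^w\hs$ is ${}^w\sigma\not\cong\sigma$. If two modules have no simple subquotient in common, every subquotient of their sum decomposes accordingly.
\end{proof}

\section{Intertwining operators}\label{S:int}

\subsection{The category $H$}
For $P,Q\in\PP(M)$ put $I_P=i_P\hs$ and $H(P,Q)=\Ho_{Z[G]}(I_P,I_Q)$. For $w\in\Gamma$, transport of structure gives $w$-semilinear isomorphisms $u_w\colon I_P\to I_{wP}$ with $u_vu_w\sim u_{vw}$.

By the geometric lemma, $r_QI_P$ is filtered by the ${}^w\hs$, $w\in W(M)$. Their central characters are distinct, also modulo $\varpi$. So the filtration splits after we invert one element of $S$, which in case (b) is prime to $\varpi$. In particular $r_QI_P$ embeds in $\bigoplus_w{}^w\hs$.

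The projection to the piece $w=1$ is adjoint to the standard intertwining operator $J_{Q|P}\colon I_P\otimes\KK\to I_Q\otimes\KK$. We recall its properties from \cite[IV]{Wal} and \cite[\S7]{Dat05}; see also \cite[Appendices B, C]{DHKM2} and \cite{MT}.
\begin{enumerate}
\item If $P,Q$ are adjacent across $\{\alpha=0\}$, then $J_{Q|P}$ is induced from the Levi subgroup $M_\alpha$ in which $M$ is maximal. Moreover $J_{P|Q}J_{Q|P}=j_\alpha$ is a non-zero rational function of the value of the unramified twist on $\Lambda\cap\mathbb Q\alpha$. It is compatible with conjugation and with reduction modulo $\ell$.
\item We have $J_{P''|P'}J_{P'|P}\sim(\prod j_\alpha)J_{P''|P}$. The product runs over the root hyperplanes which separate $P'$ from both $P$ and $P''$.
\end{enumerate}
The non-vanishing of $j_\alpha$ follows from generic irreducibility, which holds for all $G$ by \cite{Dat05,Dat09,DHKM1}. The cited statements concern the universal unramified twist, and they apply to $\hs$ after extending scalars to $S'$. In case (a) they give $j_\alpha\sim z_\alpha^{m_\alpha}$, which defines $m_\alpha\in\mathbb Z$. In case (b) they show that $j_\alpha$ is a unit at the prime $\varpi$.

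Put $\Pi=\bigoplus_PI_P$. Let $\mathcal G$ be the category of $Z[G]$-subquotients of the $\Pi^n$, and put $\Fu=\Ho_{Z[G]}(\Pi,-)$.

\begin{prop}\label{P:H}
The functor $\Fu$ is exact on $\mathcal G$. For a suitable total order $\prec$ on $\Gamma$, the left $S$-module $H(P,Q)$ has a basis
\[T_w\in J_{Q|wP}u_w+\sum_{v\prec w}\KK\,J_{Q|vP}u_v\qquad(w\in\Gamma).\]
\end{prop}
\begin{proof}
The functors $r_Q$ map $\mathcal G$ to $\mathcal M$. Second adjointness holds over $Z$ by \cite[Corollary 1.3]{DHKM1}, so
\begin{equation}\label{E:F}
\Ho_{Z[G]}(I_P,U)=E(r_{\overline P}U).
\end{equation}
This is exact by Lemma \ref{L:cusp}. Frobenius reciprocity and the same lemma give $H(P,Q)=\Ho_S(E(r_QI_P),S)$. The module $E(r_QI_P)$ is filtered by the free modules $E({}^w\hs)$ of rank one, $w\in\Gamma$. Let $(T_w)$ be dual to a basis adapted to this filtration. The adjoint of $J_{Q|wP}u_w$ induces an isomorphism from the piece $w$ to $\hs$, and over $\KK$ it kills the other pieces. After scaling by units, the $T_w$ therefore have the stated form.
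\end{proof}

We regard $\Fu(U)$ as a right module over $H=\En(\Pi)$. Since $\Pi$ is projective in $\mathcal G$, we have $\Fu(Y\otimes_H\Pi)=Y$ for every finitely generated $H$-module $Y$. For the same reason, $\Fu$ gives a bijection from the simple quotients of $\Pi$ to the simple $H$-modules and kills all other simple objects. The module $I_P\otimes_Zk$ has a finite filtration by copies of $i_P\sigma$. Hence the simple quotients of $\Pi$ are the members of $\Irr_\sigma$.

\subsection{Rank one}
\begin{lemma}\label{L:rank1}
Let $P,Q$ be adjacent across $\{\alpha=0\}$. There are $n_\alpha\geq0$ and $\zeta_\alpha\in S$ with $j_\alpha=z_\alpha^{-2n_\alpha}\zeta_\alpha$ and $z_\alpha^{n_\alpha}J_{Q|P}\in H(P,Q)$. If $n_\alpha>0$, then $z_\alpha\nmid\zeta_\alpha$, the reflection $s$ in $\{\alpha=0\}$ lies in $\Gamma$, and $H(P,Q)$ meets $J_{Q|P}+\KK u_s$. If $\ell$ is odd, then $n_\alpha\le1$.
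\end{lemma}
\begin{proof}
By induction in stages we may assume $G=M_\alpha$. If $\Gamma=1$, Proposition \ref{P:H} allows us to take $n_\alpha=0$. Otherwise $\Gamma=\{1,s\}$, $Q=sP$ and $T_1=J_{Q|P}+bu_s$ with $b\in\KK$. Then
\[T_1e^\alpha-e^\alpha T_1=b(e^{-\alpha}-e^\alpha)u_s\]
lies in $H(P,Q)$, so $bz_\alpha(e^\alpha+1)\in S$. The factor $e^\alpha+1$ is a unit if $\ell$ is odd and equals $z_\alpha$ if $\ell=2$.

Let $n=n_\alpha\geq0$ be minimal with $b_0=z_\alpha^nb\in S$. Then $z_\alpha^nJ_{Q|P}=z_\alpha^nT_1-b_0u_s$ lies in $H(P,Q)$. Conjugation by $u_s$ gives the same for $J_{P|Q}$, so $\zeta_\alpha\in S$. If $n>0$, then $z_\alpha\nmid b_0$, and both operators are injective modulo $z_\alpha$. Their composite $\zeta_\alpha$ is then not divisible by $z_\alpha$.
\end{proof}

In both cases we call $\{\alpha=0\}$ a mirror if $n_\alpha>0$.

\section{Chamber categories}\label{S:ch}

\subsection{The construction}
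In this section $S$ is any power series ring over $k$ or $\OO$ with a faithful action of a finite group $\Gamma\subseteq O(V)$. We keep the notations $\KK$ and $Z$. Let $D=\bigoplus_{w\in\Gamma}\KK R_w$ be a crossed product, so that $R_1=1$ and $R_wf=w(f)R_w$.

Suppose we are given two disjoint finite $\Gamma$-stable sets of hyperplanes in $V$. The \emph{walls} are affine, and each wall $h$ carries a non-zero $\zeta_h\in S$. The \emph{mirrors} are linear, their reflections $s_h$ lie in $\Gamma$, and each carries a non-zero $\xi_h\in S$. We assume that these elements are $\Gamma$-equivariant up to units and that $\zeta=\prod\zeta_h$ is coprime to $\xi=\prod\xi_h$. Put $S_1=S[1/\zeta]$ and $S_2=S[1/\xi]$, so that $S=S_1\cap S_2$.

A \emph{chamber} is a component of the complement of all walls and mirrors. For chambers $C,C'$, let $l(C,C')$ be the number of hyperplanes separating them, and let $\xi(C,C')$ be the product of the $\xi_h$ over the separating mirrors. For $f\in\KK^\times$, let $[f]$ be the part of the divisor of $f$ supported on the primes dividing $\zeta$. Put $d(C,C')=\sum[\zeta_h]$, summed over the separating walls. We use $d$ also for points off the walls.

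Fix a point $o$ off the walls and a subring $N\subseteq D$. We assume the following.
\begin{itemize}
\item[(A1)] $R_vR_w=cR_{vw}$, where $c\in S_1^\times$ and $2[c]=d(o,vo)+d(vo,vwo)-d(o,vwo)$.
\item[(A2)] $N$ contains $S_1$ and the $R_w$. It has a left $S_1$-basis whose determinant with respect to $(R_w)$ is $\prod_h\xi_h^{-|\Gamma|/2}$.
\end{itemize}
For $f=aR_w$ with $a\in\KK^\times$, define
\[\delta_{C,C'}(f)=2[a]+d(o,wo)+d(o,C')-d(wo,wC).\]
For $g\in\KK^\times R_v$, axiom (A1) gives
\begin{equation}\label{E:mult}
\delta_{C,C''}(gf)=\delta_{C',C''}(g)+v\,\delta_{C,C'}(f).
\end{equation}

\begin{definition}
Let $A(C,C')$ be the set of $f=\sum_wf_w\in N$, with $f_w\in\KK R_w$, such that $\delta_{C,C'}(f_w)\geq d(wC,C')$ whenever $f_w\neq0$.
\end{definition}

By \eqref{E:mult} and the triangle inequality, these are the morphisms $C\to C'$ of a $Z$-linear category $A$. A closed path crosses each wall an even number of times. Hence there is an element $R_w^{C,C'}\in S_1^\times R_w$ with $\delta_{C,C'}(R_w^{C,C'})=d(wC,C')$, and it is unique up to $S^\times$. The morphism $R_w^{C,wC}$ is an isomorphism. The morphism $R_1^{C,C'}$ is the product of the $\zeta_h$ over the walls which separate $C$ from both $C'$ and $o$. By (A2), the $R_w$ form a basis of $N[1/\xi]$. Thus
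\begin{equation}\label{E:cap}
A(C,C')=N\cap\bigoplus_wS_2R_w^{C,C'}.
\end{equation}
Our last assumption is the following.
\begin{itemize}
\item[(A3)] For each mirror $h$ there are chambers $C$ and $s_hC$, separated only by $h$, such that $A(C,s_hC)$ contains an element $\partial\in\xi_h^{-1}+\KK R_{s_h}$.
\end{itemize}
The same then holds for every other such pair $C_1,s_hC_1$. Indeed, put $r=R_1^{C,C_1}\sim R_1^{s_hC,s_hC_1}$. We have $s_hd(C,C_1)=d(s_hC,s_hC_1)=d(C,C_1)$, so \eqref{E:mult} shows that $r\partial r^{-1}\in A(C_1,s_hC_1)$.

\subsection{Straight morphisms}
We call $f\in A(C,C')$ \emph{straight of type $w$} if $f_w\sim\xi(wC,C')^{-1}R_w^{C,C'}$ and $l(vC,C')<l(wC,C')$ for every other $v$ with $f_v\neq0$.

\begin{lemma}\label{L:basis}
\begin{enumerate}
\item Let $f\colon C\to C'$ and $g\colon C'\to C''$ be straight of types $w$ and $v$. If $l(vwC,C'')=l(wC,C')+l(vC',C'')$, then $gf$ is straight of type $vw$.
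\item $A(C,C')$ contains straight morphisms of every type.
\item Any choice of one straight morphism of each type is a left $S$-basis of $A(C,C')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For any pair $(v',w')\ne(v,w)$ with $g_{v'}f_{w'}\neq0$ we have
\[l(v'w'C,C'')\leq l(w'C,C')+l(v'C',C'')<l(vwC,C'').\]
No hyperplane is crossed twice on the way from $vwC$ through $vC'$ to $C''$. So $g_vf_w$ has the required form by \eqref{E:mult}.

(2) The following morphisms are straight: $R_w^{C,wC}$, the morphism $R_1^{C,C'}$ across a single wall, and $\partial$ across a single mirror. Compose them along a minimal gallery from $wC$ to $C'$.

(3) The family is triangular with respect to $l(wC,C')$. A mirror separates $wC$ from $C'$ for exactly half of the $w\in\Gamma$. Comparing determinants, we see that the family is an $S_1$-basis of $N$ and an $S_2$-basis of $\bigoplus_wS_2R_w^{C,C'}$. Now use \eqref{E:cap}.
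\end{proof}

Let $x\in V$. A chamber is \emph{at $x$} if its closure contains $x$. For any chamber $C$, let $C^x$ be the chamber at $x$ which lies on the same side as $C$ of every hyperplane through $x$. The category $A^x$ has the chambers at $x$ as objects, and
\[A^x(C,C')=A(C,C')\cap\bigoplus_{w\in\Gamma_x}\KK R_w.\]
A minimal gallery between chambers at $x$ crosses only hyperplanes through $x$. So the straight morphisms of types $w\in\Gamma_x$ constructed above lie in $A^x(C,C')$, and they form a basis of it.

\begin{lemma}\label{L:free}
Let $C$ be a chamber. For $w$ in a set of representatives of $\Gamma_x\backslash\Gamma$, choose a straight morphism $f^w\colon C\to(wC)^x$ of type $w$. Then for every chamber $C'$ at $x$,
\[A(C,C')=\bigoplus_wA^x((wC)^x,C')\,f^w,\]
and the summand $w$ is isomorphic to $A^x((wC)^x,C')$.
\end{lemma}
\begin{proof}
Let $v\in\Gamma_x$. The hyperplanes separating $vwC$ from $(vwC)^x=v(wC)^x$ do not contain $x$. Those separating $(vwC)^x$ from $C'$ do contain $x$. Hence the lengths add up, and the claim follows from parts (1) and (3) of Lemma \ref{L:basis}.
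\end{proof}

\subsection{Simple modules}
A module over one of our categories is a contravariant additive functor. Equivalently, it is a right module over the direct sum of all morphism spaces. Fix a homomorphism from $Z$ to a field $\kappa$. In this subsection all modules are finite-dimensional over $\kappa$, with $Z$ acting through this homomorphism.

The \emph{support} of an $A$-module $L$ is the union of the $\overline C$ with $L(C)\neq0$. It is closed and $\Gamma$-stable. A chamber $C$ at $x$ is \emph{tempered} if $x$ is the point of $\overline C$ nearest to $0$, that is, if $\langle y-x,x\rangle\geq0$ for all $y\in C$. An $A^x$-module $\tau$ is tempered if it vanishes on the other chambers at $x$. Data are defined as in the introduction. We put $\Delta(x,\tau)=\tau\otimes_{A^x}A$. By Lemma \ref{L:free},
\begin{equation}\label{E:char}
\Delta(x,\tau)(C)\cong\bigoplus_{w\in\Gamma_x\backslash\Gamma}\tau((wC)^x).
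\end{equation}

\begin{theorem}\label{T:A}
For each datum, $\Delta(x,\tau)$ has a simple cosocle $L(x,\tau)$, and its radical has only composition factors $L(x',\tau')$ with $\|x'\|>\|x\|$. The points of least norm in the support of $L(x,\tau)$ form the orbit $\Gamma x$, and the restriction of $L(x,\tau)$ to $A^x$ is $\tau$. Every simple $A$-module is isomorphic to $L(x,\tau)$ for a unique datum.
\end{theorem}
\begin{proof}
Suppose that $C^x$ is tempered. For $y\in C$ and small $\epsilon>0$, the point $x+\epsilon(y-x)$ lies in $C^x$. Hence $\langle y-x,x\rangle\geq0$, and
\begin{equation}\label{E:pyth}
\|y\|^2\geq\|x\|^2+\|y-x\|^2\qquad(y\in\overline C).
\end{equation}
By \eqref{E:char}, the support of $\Delta=\Delta(x,\tau)$ thus consists of $\Gamma x$ and of points of larger norm.

Now let $C$ be at $x$ and $w\notin\Gamma_x$. The point $wx\in\overline{wC}$ violates \eqref{E:pyth}, so the summand $w$ in \eqref{E:char} vanishes. Therefore $\Delta$ restricts to $\tau$ on $A^x$. Since $\tau$ is simple and generates $\Delta$, a submodule is proper if and only if it vanishes on the chambers at $x$. So there is a unique maximal submodule, and its support contains only points of norm greater than $\|x\|$. This proves the statements on the cosocle. They show that $L(x,\tau)$ determines its datum.

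Let $L$ be any simple module and $x$ a point of least norm in its support. We may take $x$ among the fixed representatives. The restriction of $L$ to $A^x$ is non-zero and tempered. A simple submodule $\tau$ of it gives a surjection $\Delta(x,\tau)\to L$. This proves exhaustion, and with it the statement on the radical.
\end{proof}

\section{Standard modules}

\subsection{Standard modules over $\fl$}\label{S:std}
We return to the group $G$, in case (a) or (b). A mirror $h=\{\alpha=0\}$ carries $\xi_h=z_\alpha^{n_\alpha}$. Suppose we are given a $\Gamma$-stable set of walls, parallel to root hyperplanes and distinct from the mirrors. Suppose they carry equivariant elements $\zeta_h$, whose product over the walls parallel to $\{\alpha=0\}$ is $\zeta_\alpha$ up to a unit. In case (a) these are the walls of the introduction, and a wall of multiplicity $n$ carries $z_\alpha^n$. The walls of case (b) are defined in Section \ref{S:lift}. By Lemma \ref{L:rank1}, $\zeta$ and $\xi$ are coprime.

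Let $C_P$ be the chamber containing $tv$ for $v\in V_P$ and $t\gg0$. Put $R_{Q|P}=\xi(C_P,C_Q)J_{Q|P}$. By Lemma \ref{L:rank1} and the product formula, $R_{Q|P}$ lies in $H(P,Q)$, and
\begin{equation}\label{E:R}
R_{P''|P'}R_{P'|P}\sim\Big(\prod\zeta_h\Big)R_{P''|P}.
\end{equation}
The product runs over the walls separating $C_{P'}$ from both $C_P$ and $C_{P''}$. Fix $P_0\in\PP(M)$ and $o\in C_{P_0}$, and put
\[D=\KK\otimes_SH(P_0,P_0),\qquad N=H(P_0,P_0)[1/\zeta],\qquad R_w=R_{P_0|wP_0}u_w.\]
Then (A1) follows from \eqref{E:R}, and (A2) follows from Proposition \ref{P:H}. We obtain a category $A$.

Identify $I_P\otimes\KK$ with $I_{P_0}\otimes\KK$ by means of $R_{P|P_0}$. Then $H(P,Q)[1/\zeta]=N$, and \eqref{E:R} gives $R_{Q|wP}u_w\sim R_w^{C_P,C_Q}$. These elements lie in $H(P,Q)$. By Proposition \ref{P:H} and a comparison of determinants, they form a basis of $H(P,Q)[1/\xi]$. Since $H(P,Q)$ is free over $S$, \eqref{E:cap} yields
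\[H(P,Q)=A(C_P,C_Q).\]
In case (a) no wall is parallel to a mirror, so (A3) follows from Lemma \ref{L:rank1}. In case (b) it will follow from Lemma \ref{L:normal}.

For an $A$-module $L$, let $eL$ be the $H$-module $P\mapsto L(C_P)$. This is restriction to a full subcategory. Hence $e$ is exact, and it gives a bijection from the simple $L$ with $eL\neq0$ to the simple $H$-modules. We apply Theorem \ref{T:A} with $\kappa=k$. Since $\Delta(x,\tau)$ has a unique maximal submodule, a datum is aperiodic if and only if $eL(x,\tau)\neq0$.

\begin{definition}
The \emph{standard module} of a datum is $\Sc(x,\tau)=e\Delta(x,\tau)\otimes_H\Pi$. If the datum is aperiodic, $\langle x,\tau\rangle$ is the member of $\Irr_\sigma$ with $\Fu\langle x,\tau\rangle=eL(x,\tau)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{T1}]
The proof applies to both cases. The representation $\Sc=\Sc(x,\tau)$ is a quotient of a finite sum of copies of $\Pi\otimes_Zk$, so it has finite length. We have $\Fu(\Sc)=e\Delta$, where $\Delta=\Delta(x,\tau)$. Part (1) follows from \eqref{E:F} and \eqref{E:char}. Part (3) is the composite of the bijections given by Theorem \ref{T:A}, by $e$ and by $\Fu$.

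Since $e$ and $\Fu$ are exact, we have for every aperiodic datum $(x',\tau')$
\begin{equation}\label{E:dec}
[\Sc(x,\tau):\langle x',\tau'\rangle]=[\Delta(x,\tau):L(x',\tau')].
\end{equation}
This gives (4) and the multiplicity statement in (2).

Finally let $(x,\tau)$ be aperiodic, and let $Y\subseteq e\Delta$ be a submodule not contained in $e\rad\Delta$. The $A$-submodule $Y'$ generated by $Y$ is all of $\Delta$, and $eY'=Y$. Hence $e\Delta$ has cosocle $eL(x,\tau)$. For an irreducible quotient $\pi$ of $\Sc$ we have $\Ho_G(\Sc,\pi)=\Ho_H(e\Delta,\Fu\pi)$. So $\pi\cong\langle x,\tau\rangle$, and this space is a line.
\end{proof}

\begin{example}
Let $G=\gl_3(F)$, let $q$ have order $3$ in $k$, and let $\sigma=1\otimes|\cdot|\otimes|\cdot|^2$. Then $\Gamma=1$ and all $m_\alpha=1$. Take the walls $x_2-x_1=1$, $x_3-x_2=1$ and $x_1-x_3=1$, which bound a triangle in the plane $\sum x_i=0$. There is one datum for each of the seven chambers, and $x$ is the centre, the midpoint of an edge or a vertex. These match the seven multisegments
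\[[0]+[1]+[2],\qquad[i,i+1]+[i+2],\qquad[i,i+2]\qquad(i\in\mathbb Z/3).\]
The only chamber not of the form $C_P$ is the inner one. It matches the only periodic multisegment.
\end{example}

\subsection{Tempered modules}\label{S:temp}
From now on $\ell\nmid|W|$. We may assume that $G$ is not a torus, so $\ell$ is odd. By \eqref{E:index} we may take $X=\Lambda$ in both cases. We regard $k^\times$ as a subgroup of $S^\times$, in case (b) by Teichmüller representatives.

\begin{lemma}\label{L:normal}
Suppose that no wall contains $0$. Then, up to an isomorphism of $A$, we may take $o=0$ and $R_vR_w\in k^\times R_{vw}$. For each mirror $h=\{\alpha=0\}$ there is a unique $t_h\in k^\times R_{s_h}$ with $z_\alpha^{-1}(1-t_h)\in N$. It satisfies $t_h^2=1$ and $R_wt_hR_w^{-1}=t_{wh}$. In particular (A3) holds.
\end{lemma}
\begin{proof}
Let $C_0$ be a chamber at $0$. Replace $o$ by $0$ and $R_w$ by $R_w^{C_0,C_0}$. By \eqref{E:mult}, the map $f\mapsto(R_1^{C_0,C'})^{-1}fR_1^{C_0,C}$ identifies the old category with the new one, and the new cocycle takes values in $S^\times$. The group of principal units of $S$ is uniquely $|\Gamma|$-divisible. After rescaling the $R_w$, the cocycle therefore takes values in $k^\times$.

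Write $z=z_\alpha$ and $s=s_h$. By Lemma \ref{L:rank1}, $N$ contains an element $\partial=z^{-1}(1-t)$ with $t=bR_s$ and $b\in\KK$. The ring $N\cap\KK$ is finite over the normal ring $S_1$, so it equals $S_1$. Hence $b\in S_1$. Since $s(z)\sim z$, we also get
\[1-t^2=(1+t)z\partial\in zN\cap\KK=zS_1.\]
The reflection $s$ acts trivially on the domain $S_1/zS_1$, so $b^2R_s^2\equiv1$ modulo $z$. Thus $b$ is congruent to some $b_0\in k^\times$ with $b_0^2R_s^2=1$, and we take $t_h=b_0R_s$. It is unique because $z^{-1}\notin N$, and uniqueness gives the conjugation formula.
\end{proof}

Let $\Gamma_x^\circ$ be the normal subgroup of $\Gamma_x$ generated by the reflections in the mirrors through $x$. The relations $t_h^2=1$ and $t_ht_{h'}t_h=t_{s_hh'}$ imply the Coxeter relations. So the $t_h$ embed $\KK\rtimes\Gamma^\circ_x$ in $D$. Let $A^{x,\circ}$ be the intersection of $A^x$ with this subring. By the proof of Lemma \ref{L:basis}, it is generated by $S$ and the following morphisms between chambers at $x$:
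\begin{equation}\label{E:gens}
\begin{array}{ll}
w\colon C\to wC&\text{for }w\in\Gamma_x^\circ,\\
z_\alpha^{-1}(1-s_\alpha)&\text{across a mirror }\{\alpha=0\},\\
1,\text{ resp. }\zeta_h&\text{across a wall }h\text{, away from resp. towards }0.
\end{array}
\end{equation}
The straight morphisms built from galleries are each supported on one coset of $\Gamma_x^\circ$. Hence the algebra of $A^x$ is a crossed product of that of $A^{x,\circ}$ by $\Gamma_x/\Gamma_x^\circ$.

Suppose that $S$ is defined over $\OO$, and let $\chi\colon S\to\OO$ be a character fixed by $\Gamma_x$. Divide the algebras of $A^x$ and $A^{x,\circ}$ by the ideals generated by $\ker\chi\cap S^{\Gamma_x^\circ}$ and the identities of the non-tempered chambers. We obtain finite $\OO$-algebras $A^x_\chi$ and $A^{x,\circ}_\chi$, and the first is again a crossed product of the second. Their simple modules over $K$ are the simple tempered modules on which $\chi$ is the only eigenvalue of $S$. We say that these have \emph{central character} $\chi$. Their simple modules over $k$ are all the simple tempered modules.

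We call a finite $\OO$-algebra $Y$ \emph{split} if reduction modulo $\varpi$ is a bijection from its simple modules over $K$ to its simple modules over $k$.

\begin{lemma}\label{L:cliff}
Let $Y'$ be a crossed product of $Y$ by a finite group of order prime to $\ell$. Then $Y'$ is split if and only if $Y$ is.
\end{lemma}
\begin{proof}
Let $\mathfrak n\subseteq Y$ be the preimage of $\rad(Y\otimes K)$. We claim that $Y$ is split if and only if $\rad Y=\mathfrak n+\varpi Y$. If $Y$ is split, Nakayama's lemma shows that it maps onto $\prod\En_\OO(\mathcal L_i)$, where the $\mathcal L_i$ are lattices in the simple modules over $K$. The kernel is $\mathfrak n$, and the equality follows. Conversely, the equality shows that the order $Y/\mathfrak n$ has reduction $Y/\rad Y$. This order is then a product of matrix algebras over $\OO$, so $Y$ is split.

By Maschke's theorem, the two ideals for $Y'$ are $\mathfrak nY'$ and $(\rad Y)Y'$. So the equality holds for $Y'$ if and only if it holds for $Y$.
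\end{proof}

We now build a model in which splitness can be checked. Let $\Phi\subseteq\Sigma$ be a subset such that the reflections $s_\alpha$, $\alpha\in\Phi$, lie in $W(M)$ and generate a group $W'$ preserving $\Phi$. Let $c\colon\Phi\to\RR_{>0}$ be $W'$-invariant, and let $S$ be the completion of $\OO[\Lambda]$. We apply Section \ref{S:ch} to the ring $S[[\hbar]]$ and the group $W'$, with the following choices.
\begin{itemize}
\item The mirrors are the $\{\alpha=0\}$ with $\alpha\in\Phi$, and they carry $z_\alpha$.
\item The walls are the $\{\alpha=c_\alpha\}$ with $\alpha\in\Phi$, and they carry $z_\alpha-\hbar$.
\item We take $o=0$ and $R_w=w$. The ring $N$ is generated over $S_1$ by the Demazure operators $\partial_\alpha=z_\alpha^{-1}(1-s_\alpha)$.
\end{itemize}
The ring $N$ has a basis consisting of the products of Demazure operators along reduced words \cite{KK}. This gives (A2), and (A1) and (A3) are clear.

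Let $B=B(\Phi,c)$ be the quotient of the resulting category by $\hbar$. Straight morphisms remain independent modulo $\hbar$, so $B$ embeds in $\KK\rtimes W'$. The category $B^{x,\circ}$ is generated by \eqref{E:gens} with $\zeta_h=z_\alpha$. Theorem \ref{T:A} applies to $B$-modules.

\begin{prop}\label{P:model}
The category $B$ is Morita equivalent to $S\rtimes W'$. For every $x\in V$, the algebra $B^{x,\circ}_1$ attached to the trivial character is split.
\end{prop}
\begin{proof}
Choose a positive system in $\Phi$, and let $C$ be the chamber on which $\alpha>c_\alpha$ for all positive $\alpha$. All such chambers are isomorphic. Let $\alpha$ be simple. The gallery from $s_\alpha C$ to $C$ crosses three hyperplanes and gives the straight endomorphism
\[\partial_\alpha z_{-\alpha}s_\alpha=-e^{-\alpha}s_\alpha-1\]
of $C$. Products of these along reduced words are straight. Hence $B(C,C)=S\rtimes W'$.

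For the Morita equivalence we must show that, for every chamber $C'$, the composition map
\[B(C,C')\otimes_{S\rtimes W'}B(C',C)\to B(C',C')\]
is onto. The module $B(C',C)$ is free over $S$, hence projective over $S\rtimes W'$. So both sides are free left $S$-modules of rank $|W'|$. Suppose the map is not onto. Then its cokernel is supported at a prime of height at most one. We obtain a non-zero $B$-module $L$ over an algebraically closed field with $L(C)=0$, and an eigenvalue $\chi$ of $S$ on $L$ which kills at most one pair $z_{\pm\alpha}$.

A mirror can be crossed in both directions by the morphism $1$. A wall whose $z_\beta$ is not killed by $\chi$ can be crossed by elements of $S$ which act invertibly on generalized $\chi$-eigenspaces. As $L(C)=0$, some $z_\alpha$ must be killed by $\chi$. The dimension of the generalized eigenspace $L(C')_\chi$ then depends only on the position of $C'$ relative to the two walls $\alpha=\pm c_\alpha$. It is zero outside the strip between them, so it is non-zero inside.

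We may assume that $\alpha$ is simple. Let $C'$ be the neighbour of $C$ across $\{\alpha=c_\alpha\}$. The endomorphism $z_\alpha$ of $C'$ factors through $C$, so it acts by zero on $L(C')$. On the other hand $\partial_\alpha\in B(C',C')$, and
\[\partial_\alpha z_\alpha+e^{-\alpha}z_\alpha\partial_\alpha=1+e^{-\alpha}\in S^\times.\]
Thus $L(C')=0$, which is a contradiction.

At the trivial character, the simple modules of $S\rtimes W'$ over $K$ and over $k$ are those of $W'$. Since $\ell\nmid|W'|$, reduction is a bijection between them. The same therefore holds for $B$. Reduction preserves supports and commutes with restriction to $B^x$. By Theorem \ref{T:A}, applied over $K$ and over $k$, the algebra $B^x_1$ is split. Now apply Lemma \ref{L:cliff}.
\end{proof}

\subsection{Reduction of tempered representations}\label{S:lift}
We use the following theorem of Harish-Chandra and Silberger \cite[Theorem 1.6]{Sil}; see also \cite[\S1]{Hei} and \cite[\S3]{Sol}.

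\begin{theorem}\label{T:Sil}
Let $\omega$ be a unitary cuspidal complex representation of $M$. Then $j_\alpha(\omega\chi)$, as a rational function of $\chi(\alpha)$, is finite and non-zero at $0$ and $\infty$. Let $\Phi_\omega$ be the set of $\alpha\in\Sigma$ for which $j_\alpha$ has a pole at $\omega$.
\begin{enumerate}
\item If $\alpha\notin\Phi_\omega$, then $j_\alpha$ has no zero or pole at any $\omega\nu^x$.
\item If $\alpha\in\Phi_\omega$, then $s_\alpha$ lies in $W(M)$ and fixes $\omega$. The function $j_\alpha$ has a pole at $\omega\nu^x$ exactly when $\alpha(x)=0$. There is $c_\alpha>0$ such that it vanishes at $\omega\nu^x$ exactly when $\alpha(x)=\pm c_\alpha$, and these zeros are simple.
\end{enumerate}
\end{theorem}

The reflections $s_\alpha$, $\alpha\in\Phi_\omega$, fix $\omega$, so they preserve $\Phi_\omega$ and $c$. Thus the model $B(\Phi_\omega,c)$ is defined.

Assume we are in case (b), so that $\ts$ is unitary. Let $y\equiv1$ be a zero of $j_\alpha(\ts\chi)$ in the variable $\chi(\alpha)$. We claim that $y/|y|$ is a root of unity of order prime to $\ell$. Choose a unitary unramified character $\eta$ with $\eta(\alpha)=y/|y|$. By Theorem \ref{T:Sil}, $s_\alpha$ fixes $\ts\eta$. Comparing central characters and using \eqref{E:index}, we see that $\eta/s_\alpha\eta$ has finite order prime to $\ell$. Its value at $\alpha$ is $(y/|y|)^2$, which proves the claim.

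For each such zero we take the wall $h=\{x:\nu^x(\alpha)=|y|\}$ and put $\zeta_h=e^\alpha-y$. By the claim, $|y|$ is an $\ell$-adic unit and determines $y$. No wall contains $0$. The walls satisfy the requirements of Section \ref{S:std}, because $\Gamma$ fixes $\ts$ and $j_\alpha$ is a unit at $\varpi$.

An $\ell$-regular character is determined by its absolute value $\nu^x$, and we denote it by $\chi_x$. It exists if and only if the values of $\nu^x$ are $\ell$-adic units. Its stabilizer in $\Gamma$ is $\Gamma_x$. By the claim,
\begin{equation}\label{E:through}
\chi_x(\zeta_h)=0\iff x\in h,\qquad\qquad\chi_x(z_\alpha)=0\iff\alpha(x)=0.
\end{equation}
Suppose there is a tempered chamber at $x$. Then $x$ is the orthogonal projection of $0$ to the intersection of the hyperplanes through $x$. There are finitely many such points. Since the scalar product is rational, the values of $\nu^x$ are products of rational powers of the numbers $|y|$. Hence $\chi_x$ exists.

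\begin{prop}\label{P:split}
The algebra $A^x_{\chi_x}$ is split.
\end{prop}
\begin{proof}
Put $\omega=\ts\chi_x\nu^{-x}$. By \eqref{E:through}, the mirrors and walls through $x$ correspond to the poles and zeros of the $j_\alpha$ at $\omega\nu^x$. By Theorem \ref{T:Sil}, they are the mirrors and walls of $B=B(\Phi_\omega,c)$ through $x$.

The automorphism $e^m\mapsto\chi_x(m)e^m$ of $S$ commutes with $\Gamma_x$. It fixes $z_\alpha$ for the mirrors through $x$, and it sends $\zeta_h$ to a unit multiple of $z_\alpha$ for the walls through $x$. By \eqref{E:gens}, it induces an isomorphism $A^{x,\circ}_{\chi_x}\cong B^{x,\circ}_1$. Now apply Proposition \ref{P:model} and Lemma \ref{L:cliff}.
\end{proof}

Next we invert $\varpi$ and let $Z$ act through an $\ell$-regular character $\chi_x$. The functor $\Fu$ then gives a bijection from the irreducible representations with cuspidal support $(M,\ts\chi_x)$ to the simple $H\otimes_ZK$-modules.

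\begin{prop}\label{P:Cass}
Under this bijection, the tempered representations correspond to the modules $e\Delta(x,\tilde\tau)$. Here $\tilde\tau$ runs over the simple tempered $A^x$-modules over $K$ with central character $\chi_x$, and each representation occurs once.
\end{prop}
\begin{proof}
Let $L$ be a simple $A\otimes_ZK$-module. The eigenvalues of $S$ on $L$ lie in $\Gamma\chi_x$. Let $L_0(C)\subseteq L(C)$ be the generalized eigenspace for $\chi_x$. By \eqref{E:through}, neither $R_1^{C,C^x}$ nor $R_1^{C^x,C}$ vanishes at $\chi_x$. Hence
\begin{equation}\label{E:weights}
L_0(C)\cong L_0(C^x),\qquad\dim L(C)=\sum_{w\in\Gamma_x\backslash\Gamma}\dim L_0((wC)^x).
\end{equation}
On the chambers at $x$, the spaces $L_0(C)$ form a non-zero $A^x$-module $L_0$. For a chamber $C$ at $x$, the closed cone spanned by $C-x$ is the union of the $\overline{V_P}$ with $C_P^x=C$. In particular $eL\neq0$. So $eL=\Fu\tp$ for an irreducible $\tp$, and every $\tp$ with the given cuspidal support arises from exactly one $L$.

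By \eqref{E:index}, distinct unramified characters congruent to $1$ give distinct twists of $\ts$. Thus, by \eqref{E:F}, $\ts\chi_x$ occurs in $r_{\overline P}\tp$ if and only if $L_0(C_P)\neq0$. Every constituent of these Jacquet modules is conjugate to $\ts\chi_x$. Casselman's criterion \cite[Proposition III.2.2]{Wal} therefore says that $\tp$ is tempered if and only if $\langle v,x\rangle\geq0$ for all $v\in V_P$ whenever $L_0(C_P)\neq0$. By \eqref{E:weights}, this means that the module $L_0$ is tempered.

If $L_0$ is tempered and $\tilde\tau\subseteq L_0$ is simple, then $L=L(x,\tilde\tau)$. Conversely, $L=L(x,\tilde\tau)$ has $L_0=\tilde\tau$ by Theorem \ref{T:A}. In this case \eqref{E:char} and \eqref{E:weights} show that $L=\Delta(x,\tilde\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose $w\in W(M)$ carries $\ts\chi_x$ to $\ts\chi_{x'}$. Reducing modulo $\ell$ gives $w\in\Gamma$, and then $x'=wx$. By Propositions \ref{P:Cass} and \ref{P:split}, the set $\mathcal T$ is thus in bijection with the finite set of all data $(x,\tau)$ over $k$. The representation $\tp(x,\tau)$ attached to a datum has height $\|x\|$.

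Let $\tilde\tau_\OO$ be a lattice in the lift of $\tau$, and put $\tilde\Delta=\tilde\tau_\OO\otimes_{A^x}A$. By Lemma \ref{L:free}, this is a lattice in $\Delta(x,\tilde\tau)$ with reduction $\Delta(x,\tau)$. Let $\mathcal L$ be the image of $e\tilde\Delta\otimes_H\Pi$ in $\tp(x,\tau)$. It is non-zero and admissible over $\OO$, so it is a lattice. By exactness, $\Fu\mathcal L=e\tilde\Delta$. We obtain a surjection
\[\Sc(x,\tau)\twoheadrightarrow\mathcal L/\varpi\mathcal L\]
which becomes an isomorphism under $\Fu$. Its kernel therefore has no constituent in $\Irr_\sigma$.

By \eqref{E:dec}, $\pi=\langle x,\tau\rangle$ occurs once in the reduction of $\tp(x,\tau)$. It occurs in the reduction of another member $\tp(x',\tau')$ only if $\|x'\|<\|x\|$. This proves (1) and (3), with $\tp=\tp(x,\tau)$. The cosocle of $\Sc(x,\tau)$ is $\pi$, so the same holds for its non-zero quotient $\mathcal L/\varpi\mathcal L$. This proves (2).
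\end{proof}

\subsection{Arbitrary cuspidal supports}
It remains to prove Theorem \ref{T2}. We are in case (a), with $\ell\nmid|W|$.

\begin{lemma}\label{L:infty}
As a rational function of $\chi(\alpha)$, $j_\alpha(\sigma\chi)$ is finite and non-zero at $0$ and $\infty$.
\end{lemma}
\begin{proof}
The representation $\sigma$ occurs in the reduction of an integral irreducible representation $\rho$ of $M$; see \cite[Lemma 6.8]{Dat05} and \cite{DHKM1}. An irreducible representation is integral if and only if its cuspidal support is integral \cite[Corollary 1.6]{DHKM1}. So the cuspidal support $\rho_0$ of $\rho$ is integral.

The function $j_\alpha(\sigma\chi)$ is the reduction of $j_\alpha(\rho\chi)$ by \cite{MT}. Up to a constant, the latter is a product of rank one functions $j_\beta(\rho_0\chi)$; see \cite[Appendix C]{DHKM2}. By Theorem \ref{T:Sil}, it suffices to show that $\chi(\beta)$ is an $\ell$-adic unit at every zero or pole of $j_\beta(\rho_0\chi)$.

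At a pole, $s_\beta$ fixes $\rho_0\chi$, and the claim follows by comparing central characters. Consider a zero. We may choose $\chi$ integral on the centre of $M_\beta$. The representation of $M_\beta$ induced from $\rho_0\chi$ has two constituents, with Jacquet modules $\rho_0\chi$ and $s_\beta(\rho_0\chi)$. Their exponents have opposite $\ell$-adic valuations. By Casselman's criterion for the $\ell$-adic absolute value \cite[\S\S3, 6]{Dat05}, one of the constituents has bounded coefficients and is integral. Its cuspidal support is then integral, so $\chi(\beta)$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $j_\alpha$ has no pole, it is constant by Lemma \ref{L:infty}. Suppose that it has one. The values $\eta(\alpha)$ of the unramified characters $\eta$ with $\sigma\eta\cong\sigma$ form a subgroup of $k^\times$ of some finite order $f$. Then $j_\alpha$ is a function of $\chi(\alpha)^f$. Scale this coordinate to a coordinate $Y$ in which $1$ is a pole.

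By Lemma \ref{L:rank1}, applied to the twists of $\sigma$, each pole is double and lies at a twist fixed by $s_\alpha$. Two such twists differ by a character $\eta$ with $\eta(\alpha)^{2f}=1$. So the poles $y$ lie in $\{\pm1\}$, and $j_\alpha(Y)=j_\alpha(Y^{-1})$. By Lemma \ref{L:infty}, $j_\alpha$ is a constant multiple of
\[\prod_y\frac{(Y-ya_y)(Y-ya_y^{-1})}{(Y-y)^2}\]
for some $a_y\in k^\times\setminus\{1\}$.

Let $W_\sigma$ be the stabilizer in $W(M)$ of the set of unramified twists of $\sigma$. An element of $W_\sigma$ which fixes $\pm\alpha$ acts by $Y\mapsto\pm Y^{\pm1}$. If some such element exchanges the two poles, the zeros are stable under $Y\mapsto-Y$, and we can take $a_1=a_{-1}$. Hence the pairs $\{a_y^{\pm1}\}$ can be chosen $W_\sigma$-invariantly. Fix a surjective homomorphism $\varepsilon\colon\RR\to k^\times$. Choose $W_\sigma$-invariant numbers $c(\alpha,y)=c(-\alpha,y)>0$ with $\varepsilon(c(\alpha,y))^f\in\{a_y^{\pm1}\}$.

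For $x\in V$, let $\omega_x$ be the twist of $\sigma$ by $m\mapsto\varepsilon(-m(x))$. We declare $\{\alpha=c(\alpha,y)\}$ to be a wall if $\omega_x$ lies over the pole $y$ of $j_\alpha$ for $x$ on this hyperplane. These hyperplanes are distinct, avoid $0$ and form a $\Gamma$-stable set. Those parallel to $\{\alpha=0\}$ correspond to the factors $Y-ya_y^{\pm1}$ which vanish at $\sigma$. So there are $\max(m_\alpha,0)$ of them, as required.

Fix $x$. Let $\Phi$ be the set of $\alpha$ for which $j_\alpha$ has a pole $y$ at $\omega_x$, and put $c_\alpha=c(\alpha,y)$. The reflections $s_\alpha$, $\alpha\in\Phi$, fix $\omega_x$, so the model $B=B(\Phi,c)$ is defined. By construction, $A$ and $B$ have the same mirrors and walls through $x$. By Lemma \ref{L:normal} and \eqref{E:gens}, we have $A^{x,\circ}\cong B^{x,\circ}/\varpi$.

Lift the cocycle of Lemma \ref{L:normal} by Teichmüller representatives. The lifted elements $R_w$, $w\in\Gamma_x$, normalize $B^{x,\circ}$, since $R_wt_hR_w^{-1}=t_{wh}$. Together with $B^{x,\circ}$ they generate a crossed product by $\Gamma_x/\Gamma_x^\circ$, which is a lift of $A^x$ to $\OO$. It has the required property by Proposition \ref{P:model} and Lemma \ref{L:cliff}.
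\end{proof}

\end{document}
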